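\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\heis}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Nn}{\mathsf{N}}
\newcommand{\Sp}{\mathsf{C}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Spectral Isolation of Heisenberg Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
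We prove that every closed three-manifold with Nil geometry is spectrally isolated: a nearby Riemannian metric with the same Laplace spectrum is isometric to it. No symmetry is assumed of the nearby metric. The same holds in every odd dimension for closed manifolds modelled on the standard metric of the Heisenberg group. The main tool is an extension of Flynn's operator-valued Fourier slice theorem to tensor fields. It shows that, in every order, only potential tensors integrate to zero over all closed geodesics, and that the helices closing after one turn suffice up to a finite-dimensional space. A parity argument shows that enough of these helices can be heard without cancellation.
\end{abstract}

\section{Introduction}

We study the Laplace spectrum of closed manifolds modelled on the Heisenberg group $\heis=\C^n\times\R$, $n\geq1$. The product and the left-invariant metrics in question are
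\begin{align*}
(z,u)(z',u')=\left(z+z',\,u+u'+\tfrac12\operatorname{Im}(\bar z\cdot z')\right), && g_\epsilon=|dz|^2+\epsilon^{-2}\left(du-\tfrac12\operatorname{Im}(\bar z\cdot dz)\right)^2 .
\end{align*}
Call a closed connected Riemannian manifold a \emph{standard Heisenberg manifold} if it is locally isometric to $(\heis,g_\epsilon)$ for some $\epsilon>0$. When $n=1$, every left-invariant metric is isometric to some $g_\epsilon$, so this class consists of all closed three-manifolds with Nil geometry.

A metric is \emph{spectrally isolated} if all nearby metrics with the same spectrum are isometric to it. Local results of this kind are known for flat, round and hyperbolic metrics \cite{Kuwabara,Tanno,SharLocal}, and negatively curved metrics have only trivial isospectral deformations \cite{GK,CS}. On nilmanifolds rigidity can fail, as Gordon and Wilson discovered \cite{GW84}. For Heisenberg manifolds, the known positive results restrict the competing metric. Compact quotients of the three-dimensional group by lattices are determined by their spectra among such quotients \cite{GW86}, and among locally homogeneous three-manifolds \cite{LSS}. In every dimension, isospectral deformations through left-invariant metrics are trivial \cite{GW86,OP}. On the other hand, for $n\geq2$ Schueth \cite{Schueth} found metrics, arbitrarily close to certain left-invariant ones, that do have nontrivial isospectral deformations. We ask whether a standard Heisenberg manifold is isolated among \emph{all} metrics. To our knowledge this was open even in dimension three, and even for smooth deformations.

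The usual route to spectral rigidity, due to Guillemin and Kazhdan \cite{GK}, goes through the X-ray transform of symmetric $2$-tensors over closed geodesics. Here it meets two obstacles. First, almost all geodesics have conjugate points, so the energy estimates of negative curvature are unavailable. Nor is the metric locally symmetric, as it is in the results for projective spaces and compact groups \cite{EG,Ilmavirta}. Second, closed geodesics come in large families. The first variation of the wave trace sees only the mean of the X-ray transform over a family, and families of equal length may cancel.

We remove the first obstacle with an idea of Flynn \cite{Flynn}. He observed that the left translates of a helix form a homogeneous space, so that the group Fourier transform turns integration over them into composition with an explicit operator. He deduced injectivity for integrable functions on $\heis$ when $n=1$; see \cite{FlynnH} for $H$-type groups and \cite{PS} for an earlier support theorem. We carry this over to tensors on compact quotients. There the multipliers depend polynomially on the radius of the helix, up to an explicit nonzero factor, and the kernel can be found by algebra.

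For the second obstacle we work at frequencies inversely proportional to the size of the perturbation. The X-ray transform then enters the trace as a phase, as in the theory of band invariants \cite{Weinstein,CdV}, and an isospectral perturbation must have trivial phase. Hezari and Zelditch \cite{HZ} used oscillatory integrals over a degenerate family of orbits in a related way for billiards. The passage from infinitesimal rigidity to isolation, by means of heat invariants, follows the scheme of Sharafutdinov \cite{SharLocal}.

\section{Main Results}

All metrics and tensors are smooth, and spectra are those of the Laplacian on functions, with multiplicity.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a standard Heisenberg manifold. There are $N\in\mathbb N$ and $\delta>0$ such that every Riemannian metric $g$ on $M$ which is isospectral to $g_0$ and satisfies $\|g-g_0\|_{C^N}<\delta$ is isometric to $g_0$.
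\end{theorem}

\begin{corollary}\label{deform}
Let $(g_t)_{t\in[0,1]}$ be a path of isospectral metrics, continuous in the $C^\infty$ topology, with $(M,g_0)$ a standard Heisenberg manifold. Then every $g_t$ is isometric to $g_0$.
\end{corollary}

Theorem \ref{main} covers every left-invariant model metric in dimension three. For $n\geq2$ there are left-invariant metrics other than the $g_\epsilon$, and we make no claim about their isolation (see Remark \ref{other}).

We regard a symmetric $m$-tensor as a function on $T^*M$ that is a homogeneous polynomial of degree $m$ on each fiber. Let $\X$ generate the geodesic flow. A tensor is \emph{potential} if it equals $\X v$ for a symmetric $(m-1)$-tensor $v$; for $m=0$ this means that it is zero. The potential $2$-tensors are the Lie derivatives of the metric.

\begin{theorem}\label{tomography}
On a standard Heisenberg manifold, a symmetric tensor of any order $m\geq0$ whose integral over every closed geodesic vanishes is potential.
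\end{theorem}

Theorem \ref{main} needs a version with less data. After a dilation of $\heis$ and a rescaling of the metric we may, and always will, take $\epsilon=1$. Then $M$ has a finite cover $\hM=\Gamma\backslash\heis$, with $\Gamma$ a lattice whose center is $\{(0,\pi aj):j\in\Z\}$ for some $a>0$. In the left-invariant frame a covector has components $(\zeta,\lambda)\in\C^n\times\R$. The geodesics with $\lambda=1$ are the left translates of the helices
\begin{align*}
\gamma_\zeta(t)=\left(-ie^{it}\zeta,\ \tfrac t2(|\zeta|^2+2)\right).
\end{align*}
They close after one turn when $|\zeta|^2=aj-2$. For each integer $j>2/a$ we define
\begin{align*}
I_jf(x,\zeta):=\int_0^{2\pi}f\left(x\gamma_\zeta(t),e^{it}\zeta,1\right)dt,\qquad x\in\hM,\quad|\zeta|^2=aj-2 .
\end{align*}
Let $f_0(\zeta)$ be the mean of $f(x,\zeta,0)$ over $x\in\hM$. We view $f_0$ as a tensor with constant coefficients.

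\begin{theorem}\label{helices}
Let $f$ be a symmetric $m$-tensor on $\hM$. If $I_jf=0$ for all $j$ in a set $\mathcal J\subset\mathbb N$ of positive upper density, then $f-f_0$ is potential.
\end{theorem}

The proof starts from a Fourier slice theorem. Let $\mathcal H$ be Bargmann--Fock space in the variable $w\in\C^n$, and let $\beta_h$ be the representation \eqref{beta}. Write $\Nn=w\cdot\partial_w$, and let $\Pi_l$ be the projection onto $\ker(\Nn-l)$, which is zero for $l<0$. Let $S_m$ be the space of homogeneous polynomials of degree $m$ in $S=\C[\zeta,\bar\zeta,\lambda]$. We call $\Sp=\zeta\cdot\partial_\zeta-\bar\zeta\cdot\partial_{\bar\zeta}$ the \emph{spin}. The component of an $m$-tensor in a copy of $\beta_h$ inside $L^2(\hM)$ is an element $F\in S_m\otimes\mathcal H$, and we split it as
\begin{align*}
F=\sum_{p\in\Z}F_p,\qquad(\Sp+\Nn)F_p=pF_p .
\end{align*}

\begin{theorem}[Fourier slice theorem for tensors]\label{slice}
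Let $h>0$ with $ah\in\Z$. If $f$ has component $F$ in a copy of $\beta_h$, then the component of $I_jf(\cdot,\zeta)$ in that copy is
\begin{align}\label{sliceformula}
2\pi\sum_{p\in\Z}\Pi_{p+haj}\,\beta_h(-i\zeta,0)\,F_p(\zeta,1).
\end{align}
\end{theorem}

For $n=1$ and $m=0$ this is the compact form of Flynn's slice theorem for $g_\epsilon$ \cite[Theorem 3]{Flynn}, whose multiplier has Laguerre functions as entries.

\section{Preliminaries}

\subsection{Heisenberg manifolds and their geodesics}\label{geometry}

Write $z_r=x_r+iy_r$. The fields $X_r=\partial_{x_r}-\frac12y_r\partial_u$, $Y_r=\partial_{y_r}+\frac12x_r\partial_u$ and $T=\partial_u$ form a left-invariant orthonormal frame. Every isometry of $\heis$ is a left translation composed with a map $(z,u)\mapsto(Rz,\pm u)$, where either $R$ is unitary and the sign is $+$, or $R$ is antiunitary and the sign is $-$ \cite{Wilson}. Write $M=\Lambda\backslash\heis$. By Auslander's theorem \cite{Auslander}, $\Gamma=\Lambda\cap\heis$ is a lattice of finite index in $\Lambda$. The group $G=\Lambda/\Gamma$ acts on $\hM$ with quotient $M$, and an element of $G$ is determined by its linear part $R$. The image $\bar\Gamma$ of $\Gamma$ in $\C^n$ is a lattice.

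For a covector $\xi$ put $\zeta_r=\xi(X_r)+i\xi(Y_r)$ and $\lambda=\xi(T)$. The geodesic flow $\Phi_t$ of $H=\frac12(|\zeta|^2+\lambda^2)$ satisfies
\begin{align*}
\dot z=\zeta,\qquad\dot u=\tfrac12\operatorname{Im}(\bar z\cdot\zeta)+\lambda,\qquad\dot\zeta=i\lambda\zeta,\qquad\dot\lambda=0 .
\end{align*}
With $Z_r=\frac12(X_r-iY_r)$, its generator is
\begin{align}\label{generator}
\X=\zeta\cdot Z+\bar\zeta\cdot\bar Z+\lambda T+i\lambda\Sp .
\end{align}
There are three kinds of closed geodesic on $\hM$.
\begin{itemize}
\item \emph{Horizontal} ones have $\lambda=0$, and their lengths are the numbers $|z_0|$ with $z_0\in\bar\Gamma\setminus\{0\}$. Indeed, if $(z_0,u_0)\in\Gamma$ and $\operatorname{Im}(\bar z\cdot z_0)=u_0$, then $t\mapsto(z,0)(tz_0,0)$ closes at $t=1$.
\item \emph{Vertical} ones have $\zeta=0$, and their lengths are multiples of $\pi a$.
\item \emph{Helices} make $k\geq1$ turns while rising or falling by $\pi aj$, where $aj>2k$. Parametrized with period one, they fill the sets
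\begin{align}\label{families}
\mathcal Z^\pm_{k,j}=\left\{\lambda=\pm2\pi k,\ |\zeta|^2=4\pi^2k(aj-2k)\right\}\subset T^*\hM,
\end{align}
which are compact, connected and of dimension $4n$. Their length is $L_{k,j}=2\pi\sqrt{k(aj-k)}$.
\end{itemize}
Only finitely many of these lengths, and finitely many pairs $(k,j)$, occur below a given bound. The $|G|$-th iterate of a closed geodesic of $M$ lifts to one of $\hM$, so the length spectrum of $M$ is discrete too.

\subsection{The group Fourier transform}\label{fourier}

The space $\mathcal H$ consists of the entire functions on $\C^n$ that are square integrable against $e^{-|w|^2}$. For $h>0$, in the normalization of \cite{Flynn},
\begin{align}\label{beta}
\beta_h(z,u)\varphi(w)=e^{2ihu-\sqrt h\,w\cdot\bar z-h|z|^2/2}\varphi(w+\sqrt h\,z).
\end{align}
In this representation $Z_r$, $\bar Z_r$ and $T$ act as $\sqrt h\,\partial_{w_r}$, $-\sqrt h\,w_r$ and $2ih$.

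Under right translation, $L^2(\hM)$ is the orthogonal sum of the following irreducible pieces \cite{GW86,Folland}:
\begin{itemize}
\item the characters $\chi_\eta=e^{i\operatorname{Re}(\bar\eta\cdot z)}$, with $\eta$ in the lattice dual to $\bar\Gamma$;
\item for each $h>0$ with $ah\in\Z$, exactly $c_\Gamma h^n$ copies of $\beta_h$, where $c_\Gamma>0$ is a constant;
\item the complex conjugates of these copies.
\end{itemize}
On a copy of $\beta_h$ the nonnegative Laplacian is
\begin{align}\label{spectrum}
\Delta=2h(2\Nn+n)+4h^2 .
\end{align}
In particular, polynomials in $w$ correspond to finite sums of eigenfunctions, and hence to smooth functions on $\hM$.

\section{Proof of Theorems \ref{tomography}, \ref{helices} and \ref{slice}}

\subsection{Proof of Theorem \ref{slice}}

Since $I_j$ is an integral of right translations, it acts separately on each irreducible piece. On a copy of $\beta_h$ it sends $F$ to
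\begin{align*}
\int_0^{2\pi}\beta_h(\gamma_\zeta(t))F(e^{it}\zeta,1)\,dt .
\end{align*}
From \eqref{beta} and $|\zeta|^2+2=aj$ we get
\begin{align*}
\beta_h(\gamma_\zeta(t))=e^{ithaj}e^{-it\Nn}\beta_h(-i\zeta,0)e^{it\Nn},\qquad F_p(e^{it}\zeta,1)=e^{it(p-\Nn)}F_p(\zeta,1).
\end{align*}
The integrand for $F_p$ is therefore $e^{it(p+haj-\Nn)}\beta_h(-i\zeta,0)F_p(\zeta,1)$. As $p+haj$ is an integer, its integral is the $p$-th term of \eqref{sliceformula}. The operator is bounded on $S_m\otimes\mathcal H$, so we may sum over $p$. \qed

\subsection{Nonzero central frequencies}

In the algebra below, $\zeta$, $\bar\zeta$ and $\lambda$ are independent variables. Since the spin on $S_m$ lies between $-m$ and $m$, each $F_p$ is a polynomial in $w$ of degree at most $p+m$.

\begin{proposition}\label{nonzero}
Suppose that \eqref{sliceformula} vanishes on the sphere $|\zeta|^2=aj-2$ for infinitely many $j$. Then for every $p$ there is $U\in S_{m-1}\otimes\C[w]$ with $F_p=\X U$.
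\end{proposition}

\begin{proof}
Fix $p\geq-m$, and put $d=p+m$ and $c=p+2h$. By \eqref{generator}, $\X$ acts on $\ker(\Sp+\Nn-p)$ as the $S$-linear operator
\begin{align*}
D=\sqrt h\,(\zeta\cdot\partial_w-\bar\zeta\cdot w)-i\lambda(\Nn-c).
\end{align*}
Let $\mathbb K$ be the fraction field of $S$. Looking at the top degree in $w$, we see that $D$ is injective on $\mathbb K[w]$.

\emph{Step 1: a polynomial identity.} Set $\lambda=1$ and
\begin{align*}
y=-i\sqrt h\,\zeta,\qquad b=-w\cdot\bar y,\qquad l=c+h\,\zeta\cdot\bar\zeta .
\end{align*}
Write $F_p(\zeta,1)(w+y)=\sum_{r=0}^dA_r$, with $A_r$ homogeneous of degree $r$ in $w$. Then
\begin{align*}
\beta_h(-i\zeta,0)F_p(\zeta,1)=e^{-|y|^2/2}e^{b}\sum_{r=0}^dA_r .
\end{align*}
On the $j$-th sphere we have $l=p+haj$. The terms of \eqref{sliceformula} are mutually orthogonal, so each vanishes. For $l\geq d$, the part of degree $l$ of $e^b\sum A_r$ is $b^{l-d}/l!$ times
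\begin{align}\label{charlier}
\sum_{r=0}^d(l)_r\,b^{d-r}A_r,\qquad(l)_r:=l(l-1)\cdots(l-r+1).
\end{align}
Now \eqref{charlier} is a polynomial in $(\zeta,\bar\zeta,w)$ which vanishes for $\zeta$ on infinitely many concentric spheres. Hence it is identically zero.

\emph{Step 2: a rational solution.} At $\lambda=1$ we have $iD=(w-y)\cdot(\partial_w-\bar y)-l$. The substitution $w\mapsto w+y$ turns this into $\Nn+b-l$. Define $U_{-1}=0$ and
\begin{align*}
(l-r)U_r=bU_{r-1}-A_r,\qquad0\leq r\leq d .
\end{align*}
Then $U_r$ is homogeneous of degree $r$ in $w$, with coefficients rational in $(\zeta,\bar\zeta)$. Multiply the $r$-th equation by $(l)_rb^{d-r}$ and add. The sum telescopes, and shows that $-(l)_{d+1}U_d$ equals \eqref{charlier}. So $U_d=0$, and $(\Nn+b-l)\sum U_r=\sum A_r$.

Undoing the substitution and restoring $\lambda$ by homogeneity, we obtain $U\in\mathbb K[w]$, homogeneous of degree $m-1$ in $(\zeta,\bar\zeta,\lambda)$, with $DU=F_p$. Since $D$ is injective and commutes with $\Sp+\Nn$, we also have $(\Sp+\Nn)U=pU$.

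\emph{Step 3: there are no poles.} Write $U=U'/q$, where $U'\in S[w]$ and $q\in S$ have no common factor. Let $q_1$ be an irreducible factor of $q$. In the integral domain $(S/q_1)[w]$ we have $DU'=0$ and $U'\neq0$. The top degree in $w$ gives $\bar\zeta\cdot w=0$, so $q_1$ divides every $\bar\zeta_r$. This is impossible for $n\geq2$.

For $n=1$ it leaves $q=\bar\zeta^{\,e}$ with $e\geq1$, up to a constant. Let $r$ be the degree in $w$ of $U'$ modulo $\bar\zeta$. The coefficient of $w^r$ in $DU'\equiv0$ gives $r=c$. On the other hand, $U'$ contains a monomial $\zeta^\alpha\lambda^{\alpha'}w^r$ with $\alpha\geq0$. The corresponding monomial of $U$ has spin $\alpha+e$, so $p=\alpha+e+r>c$. This contradicts $c=p+2h$.

Thus $U\in S_{m-1}\otimes\C[w]$ and $\X U=DU=F_p$.
\end{proof}

\subsection{The characters}

\begin{proposition}\label{characters}
Let $\eta\neq0$ and $F\in S_m$. If $I_j(\chi_\eta F)=0$ for all $j$ in a set of positive upper density, then $\chi_\eta F=\X(\chi_\eta U)$ for some $U\in S_{m-1}$.
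\end{proposition}

\begin{proof}
Put $\omega=\frac12\bar\eta\cdot\zeta$. After cancelling the factor $\chi_\eta$, the operators $\X$ and $I_j$ become
\begin{align*}
D=i(\omega+\bar\omega+\lambda\Sp),\qquad F\mapsto\int_0^{2\pi}\exp\left(e^{it}\omega-e^{-it}\bar\omega\right)F(e^{it}\zeta,1)\,dt .
\end{align*}
We work in $S'=S[\omega^{-1},\bar\omega^{-1}]$. Where $\omega\neq0$, the integral annihilates $DS'$, since the integrand is then the derivative of a periodic function.

If the highest spin in $F$ is at least $2$, and $F^+$ is the corresponding component, subtracting $D(F^+/i\omega)$ lowers the highest spin. If the lowest spin is negative, with component $F^-$, subtracting $D(F^-/i\bar\omega)$ raises the lowest spin and creates no spin above $1$. After finitely many steps,
\begin{align*}
F=DU+A+B,
\end{align*}
where $U,A,B\in S'$ are homogeneous of degrees $m-1,m,m$, and $A$ and $B$ have spin $0$ and $1$. By the generating function of the Bessel functions, the hypothesis reads
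\begin{align}\label{bessel}
A(\zeta,1)J_0(2|\omega|)-\frac{\bar\omega}{|\omega|}B(\zeta,1)J_1(2|\omega|)=0\qquad\text{when }|\zeta|^2=aj-2,\ \omega\neq0 .
\end{align}

Restrict to a ray $\zeta=\varrho\zeta_0$ with $|\zeta_0|=1$ and $\bar\eta\cdot\zeta_0\neq0$. Up to a power of $\varrho$, the left side of \eqref{bessel} is an entire function of $\varrho$ of exponential type. The number of its zeros in $[0,\varrho_0]$ is at least a fixed multiple of $\varrho_0^2$ for arbitrarily large $\varrho_0$. By Jensen's formula it vanishes identically. On the ray, $A$ and $B$ are Laurent polynomials in $\varrho$, while $J_0$ and $J_1$ each have infinitely many positive zeros and have none in common. Hence $A=B=0$, and $F=DU$.

Suppose $U=U'/\omega^e$, where $e\geq1$ and $U'\in S[\bar\omega^{-1}]$ is not divisible by $\omega$. Then
\begin{align*}
\left(\bar\omega+\lambda(\Sp-e)\right)U'\equiv0\pmod\omega .
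\end{align*}
So $\bar\omega$ annihilates the component of lowest spin of $U'$ modulo $\omega$. This is impossible, because $S[\bar\omega^{-1}]/(\omega)$ is an integral domain. The same argument with the highest spin excludes a pole along $\bar\omega=0$. Thus $U\in S_{m-1}$.
\end{proof}

\subsection{Proof of Theorems \ref{helices} and \ref{tomography}}

\begin{proof}[Proof of Theorem \ref{helices}]
Each irreducible component of $f$ satisfies the hypothesis. The components along $\chi_\eta$, $\eta\neq0$, are potential by Proposition \ref{characters}. The pieces $F_p$ of the components in $\beta_h$ are potential by Theorem \ref{slice} and Proposition \ref{nonzero}. Since $\X$ and $I_j$ are real operators, the same holds in the conjugate representations.

There remains the mean $F\in S_m$ of $f$, on which $\X=i\lambda\Sp$. Here $I_jF$ is $2\pi$ times the spin zero part of $F$ at $\lambda=1$. That part vanishes on infinitely many spheres, so it is zero. Therefore $F-f_0=\lambda\sum_{k\neq0}F^{(k)}$ with $F^{(k)}\in S_{m-1}$ of spin $k$, and
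\begin{align*}
F-f_0=\X\sum_{k\neq0}F^{(k)}/(ik).
\end{align*}

We have shown that $f-f_0$ is an $L^2$ limit of potential tensors. The symmetrized covariant derivative has injective symbol, so every smooth tensor is the sum of a smooth potential tensor and a tensor orthogonal to all potential tensors \cite{BE}. For $f-f_0$ the second summand must vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tomography}]
Lift $f$ to $\hM$. By Theorem \ref{helices}, $f=\X v+f_0$. Integrating over a horizontal closed geodesic gives $f_0(z_0)=0$ for each $z_0\in\bar\Gamma\setminus\{0\}$, so $f_0=0$. Averaging $v$ over $G$ gives a solution on $M$.
\end{proof}

\begin{remark}\label{other}
Theorem \ref{tomography} does not extend to all left-invariant metrics when $n\geq2$. Take $n=2$, and rescale the metric on the two coordinate planes so that $\zeta_1$ and $\zeta_2$ rotate at incommensurable rates. Take a lattice with a nontrivial character $\chi_\eta$ depending only on $z_2$. Every closed geodesic has $\lambda=0$, $\zeta_1=0$ or $\zeta_2=0$, and in each case $\lambda\zeta_1\chi_\eta$ integrates to zero. But this tensor is not potential. If it were $\X(\chi_\eta U)$ with $U$ linear, setting $\lambda=0$ would force $U$ to be a multiple of $\lambda$, and then $\X(\chi_\eta U)$ would not involve $\zeta_1$.
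\end{remark}

\section{Isospectral metrics}

\begin{definition}
A real symmetric $2$-tensor $f$ on $M$ is an \emph{isospectral direction} if there are metrics $g_\nu=g_0+\delta_\nu f_\nu$, $\nu\geq1$, all isospectral to $g_0$, with $0<\delta_\nu\to0$ and $f_\nu\to f$ in $C^\infty$.
\end{definition}

We first show that isospectral directions are potential. We then show that a failure of Theorem \ref{main} would produce one that is not.

\subsection{Fixed points of the time-one flow}

The map $\phi^{-1}\Phi_1$ acts on $T^*\hM$ for each $\phi\in G$.

\begin{lemma}\label{fixed}
Let $\kappa=\phi^{-1}\Phi_1$, and consider a fixed point of $\kappa$ with $\zeta\neq0$. Let $K=\ker(d\kappa-1)$ at that point. If $\phi=1$ and the point lies in some $\mathcal Z^\pm_{k,j}$, then $K$ is the tangent space of $\mathcal Z_{k,j}^\pm$. Otherwise $\dim K<4n$.
\end{lemma}

\begin{proof}
Lift the point to $T^*\heis$. It is fixed by $\psi^{-1}\Phi_1$ for some $\psi\in\Lambda$, which acts on $\C^n$ by $z\mapsto z_0+Rz$. Among the fixed point equations are
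\begin{align}\label{fixedeq}
z+\zeta\int_0^1e^{i\lambda t}dt=z_0+Rz,\qquad e^{i\lambda}\zeta=R\zeta,\qquad\lambda=\pm\lambda .
\end{align}
A vector in $K$, with components $(z',u',\zeta',\lambda')$, satisfies their linearizations.

If $R$ is antiunitary, the third equation gives $\lambda'=0$. If $R$ is unitary, the second gives $(R-e^{i\lambda})\zeta'=i\lambda'e^{i\lambda}\zeta$. The range of $R-e^{i\lambda}$ is orthogonal to its kernel, which contains $\zeta$, so again $\lambda'=0$.

Let $\mathcal E$ be the radial vector field on the fibers and $\Omega$ the symplectic form. By homogeneity of the flow, $d\kappa\,\mathcal E=\mathcal E+\X$. For $v\in K$ we get $\Omega(v,\mathcal E)=\Omega(v,\mathcal E+\X)$, that is, $dH(v)=0$. Hence
\begin{align*}
K\subset K_0:=\ker d\lambda\cap\ker d|\zeta|^2,\qquad\dim K_0=4n .
\end{align*}
The sets $\mathcal Z^\pm_{k,j}$ are fixed by $\Phi_1$ and have tangent space $K_0$, which proves the first claim.

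Suppose conversely that $K=K_0$. Taking $\zeta'=0$ and $z'$ arbitrary in the first equation of \eqref{fixedeq} gives $R=1$. So $\phi=1$, and $\lambda\in2\pi\Z$ by the second equation. If $\lambda=0$, the first equation forces $\zeta'=0$ on $K$, although $K_0$ contains a vector with $\zeta'=i\zeta$. Thus $\lambda\neq0$, and the point lies on a closed helix.
\end{proof}

\subsection{The signs in the trace formula}

Let $P_0=\frac12\hbar^2\Delta$ on $\hM$. By Lemma \ref{fixed}, each family $\mathcal Z=\mathcal Z_{k,j}^\pm$ is a clean component of the fixed set of $\Phi_1$. Lemma \ref{trace}(b) in the Appendix attaches to it a smooth positive density $\mu_{\mathcal Z}$ and a phase $\theta_{\mathcal Z}(\hbar)$. We read off the phase from the explicit spectrum; compare \cite{Pesce}.

\begin{lemma}\label{sign}
We have $\theta_{\mathcal Z}(\hbar)=(-1)^{nk}e^{iL_{k,j}^2/2\hbar}+O(\hbar)$.
\end{lemma}

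\begin{proof}
The joint spectrum of $-iT$ and $\Delta$ is symmetric under a change of sign of $-iT$, so it suffices to treat $\mathcal Z^+_{k,j}$. Let $B=\varphi_1(-i\hbar T)\varphi_2(P_0)$, where $\varphi_1,\varphi_2\geq0$ are cutoffs equal to one at $2\pi k$ and $L_{k,j}^2/2$, with small supports. This is a compactly microlocalized pseudodifferential operator with principal symbol $\varphi_1(\lambda)\varphi_2(H)$.

On the space $\{\Nn=l\}$ in a copy of $\beta_h$, put $\lambda=2\hbar h$ and $\sigma=\hbar(l+n/2)$. By \eqref{spectrum}, $P_0$ acts there as $\lambda\sigma+\lambda^2/2$. The total multiplicity is
\begin{align*}
c_\Gamma h^n\binom{l+n-1}{n-1}=\hbar^{1-2n}\left(c\,\lambda^n\sigma^{n-1}+O(\hbar)\right),\qquad c>0,
\end{align*}
and the expression in parentheses is a polynomial in $(\lambda,\sigma,\hbar)$. The cutoffs confine $(\lambda,\sigma)$ to a compact subset of $(0,\infty)^2$.

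Apply Poisson summation in the integers $ah$ and $l$, with dual variables $j'$ and $k'$. This writes $\Tr(e^{-iP_0/\hbar}B)$ as
\begin{align*}
\sum_{j',k'\in\Z}(-1)^{nk'}\,\frac a2\,\hbar^{-1-2n}\iint e^{\frac i\hbar\left(\pi aj'\lambda+2\pi k'\sigma-\lambda\sigma-\lambda^2/2\right)}\left(c\,\lambda^n\sigma^{n-1}+O(\hbar)\right)\varphi_1\varphi_2\,d\lambda\,d\sigma .
\end{align*}
The phase is stationary at $\lambda=2\pi k'$, $\sigma=\pi(aj'-2k')$. This point lies in the support only for $(j',k')=(j,k)$, and integration by parts shows that the other terms sum to $O(\hbar^\infty)$. The critical value is $2\pi^2k(aj-k)=L_{k,j}^2/2$, and the Hessian has signature zero. By stationary phase,
\begin{align*}
\Tr(e^{-iP_0/\hbar}B)=(-1)^{nk}e^{iL^2_{k,j}/2\hbar}\,\hbar^{-2n}\left(c'+O(\hbar)\right),\qquad c'>0 .
\end{align*}
Comparison with Lemma \ref{trace}(b) completes the proof.
\end{proof}

For odd $n$, families of equal length can thus have opposite signs. The next lemma lets us avoid this.

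\begin{lemma}\label{parity}
There is a set $\mathcal J$ of integers $j>2/a$, of lower density at least $1/2$, such that for every $j\in\mathcal J$:
\begin{itemize}
\item[(i)] if $L_{k,j'}=L_{1,j}$, then $k$ is odd;
\item[(ii)] no vertical closed geodesic of $M$ has length $L_{1,j}$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation in (i) is $k(aj'-k)=aj-1$. If $a$ is irrational it forces $k=1$. If $a=p_0/q_0$ in lowest terms, it reads
\begin{align*}
k(p_0j'-q_0k)=p_0j-q_0 .
\end{align*}
As $p_0$ and $q_0$ are not both even, the right side is odd for all $j$ in at least one class modulo $2$. For these $j$, $k$ is odd.

Vertical closed geodesics of $M$ have lengths in $\pi a|G|^{-1}\Z$. The numbers $L_{1,j}$ with $j\leq J$ are distinct and of size $O(\sqrt J)$. So (ii) excludes only $O(\sqrt J)$ of them.
\end{proof}

\subsection{Isospectral directions are potential}

Let $f$ be an isospectral direction. Conjugating by the square root of the ratio of the volume densities, we transfer the Laplacian of $g_\nu$ to $L^2(M,g_0)$, where it becomes
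\begin{align*}
\Delta_\nu=\Delta+\delta_\nu V_\nu .
\end{align*}
The $V_\nu$ are formally self-adjoint differential operators of order two. Their coefficients converge in $C^\infty$ to those of an operator $V(f)$, which is linear in $f$ and has principal symbol $-f$. We use the same notation for the lifts of all these objects to $\hM$.

\begin{proposition}\label{hear}
For every $j$ in the set $\mathcal J$ of Lemma \ref{parity}, we have $I_jf=0$.
\end{proposition}

\begin{proof}
Put $L=L_{1,j}$. Choose $\chi\in C_c^\infty(0,\infty)$ with $\chi(L^2/2)=1$, whose support contains $\ell^2/2$ for no other length $\ell$ of a closed geodesic of $M$. Fix $s>0$, and let $\hbar=\delta_\nu/s$. Then
\begin{align*}
P:=\tfrac12\hbar^2\Delta_\nu=P_0+\hbar Q,\qquad Q=\tfrac s2\hbar^2V_\nu .
\end{align*}
The operators $Q$ form a bounded semiclassical family, and their principal symbols tend to $-\frac s2f$. By Lemma \ref{propagator}, on $\hM$ we have $e^{-iP/\hbar}\chi(P)=e^{-iP_0/\hbar}B+O(\hbar^\infty)$. Here $B$ stays in a bounded family of pseudodifferential operators, and its principal symbol is
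\begin{align*}
\chi(H)e^{isA/2}+o(1),\qquad A:=\int_0^1f\circ\Phi_t\,dt .
\end{align*}

By isospectrality, $e^{-iP/\hbar}\chi(P)$ and $e^{-iP_0/\hbar}\chi(P_0)$ have the same trace on $L^2(M)$. This space is the range of the projection $|G|^{-1}\sum_{\phi\in G}\phi^*$ on $L^2(\hM)$. Therefore
\begin{align*}
\sum_{\phi\in G}\Tr\left(\phi^*e^{-iP_0/\hbar}\left(B-\chi(P_0)\right)\right)=O(\hbar^\infty).
\end{align*}

Every fixed point of $\phi^{-1}\Phi_1$ in $H^{-1}(\operatorname{supp}\chi)$ lies on a closed geodesic of $M$ of length $L$. By Lemma \ref{parity}(ii), it has $\zeta\neq0$. Split the traces with a microlocal partition of unity. By Lemmas \ref{fixed} and \ref{trace}(a), all contributions are $O(\hbar^{-2n+1/2})$, except those of the finitely many families $\mathcal Z=\mathcal Z^\pm_{k,j'}$ of length $L$ in the term $\phi=1$. By Lemmas \ref{sign} and \ref{parity}(i), these families all have the phase $(-1)^ne^{iL^2/2\hbar}+O(\hbar)$. Divide by this phase, multiply by $\hbar^{2n}$, and let $\nu\to\infty$. Lemma \ref{trace}(b) gives
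\begin{align*}
\sum_{\mathcal Z}\int_{\mathcal Z}\left(e^{isA/2}-1\right)d\mu_{\mathcal Z}=0 .
\end{align*}
The real part of the integrand is nonpositive and the densities are positive. Hence $\cos(sA/2)=1$ on each $\mathcal Z$. This holds for all $s>0$, so $A=0$ on $\mathcal Z^+_{1,j}$. By homogeneity, $I_jf=0$.
\end{proof}

\begin{proposition}\label{infinitesimal}
Every isospectral direction is potential.
\end{proposition}

\begin{proof}
By Proposition \ref{hear} and Theorem \ref{helices}, $f=\X v+f_0$ on $\hM$. We must show that $f_0=0$.

Let $\Delta\varphi=E\varphi$ on $M$. The resolvents of $\Delta_\nu$ converge to that of $\Delta$, and the spectrum does not move. So the projection $\varphi_\nu$ of $\varphi$ onto $\ker(\Delta_\nu-E)$ tends to $\varphi$ in $L^2$. Moreover
\begin{align*}
0=\langle(\Delta_\nu-E)\varphi,\varphi_\nu\rangle=\delta_\nu\langle V_\nu\varphi,\varphi_\nu\rangle .
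\end{align*}
Dividing by $\delta_\nu$ and passing to the limit, we get $\langle V(f)\varphi,\varphi\rangle=0$. We now compute on $\hM$. Differentiating the Dirichlet form gives
\begin{align*}
\langle V(f)\varphi,\varphi\rangle=\int-f(\nabla\varphi,\nabla\bar\varphi)+\tfrac12(\tr f)\left(|\nabla\varphi|^2-E|\varphi|^2\right).
\end{align*}
The Lie derivative $\X v$ contributes nothing, because $V(\X v)$ is the commutator of $\Delta$ with a first order operator. Since $\tr f_0$ is constant, we conclude that
\begin{align}\label{hadamard}
\int_{\hM}f_0(\nabla\varphi,\nabla\bar\varphi)=0 .
\end{align}

Take $\eta$ in the dual lattice, fixed by no linear part $R\neq1$ of an element of $G$. The function $\varphi=\sum_{\phi\in G}\chi_\eta\circ\phi$ is an eigenfunction on $M$. Up to unimodular constants, its summands are the distinct characters $\chi_{R^{-1}\eta}$. Since $f$ is $G$-invariant, $f_0$ is invariant under each $R$. Thus \eqref{hadamard} says that $f_0(\eta)=0$. A polynomial that vanishes at all points of a lattice outside finitely many proper subspaces is zero. So $f_0=0$, and averaging $v$ over $G$ finishes the proof.
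\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proposition}\label{compact}
Let $g_\nu=g_0+e_\nu$ be isospectral to $g_0$, with $e_\nu$ divergence free for $g_0$ and $e_\nu\to0$ in $C^\infty$. Then for every $r\geq3$ there is $C_r$ such that $\|e_\nu\|_{H^r}\leq C_r\|e_\nu\|_{L^2}$ for all large $\nu$.
\end{proposition}

\begin{proof}
Let $\alpha_r$ be the heat invariants, recalled in Section \ref{heat}. The $L^2$ gradient of $\alpha_r$ at $g_0$ is a natural tensor, so its lift to $\heis$ is invariant under left translations and under $U(n)$. Such symmetric $2$-tensors form a plane. The gradients of $\alpha_0$ and $\alpha_1$ are nonzero multiples of $g_0$ and of its Einstein tensor. They span this plane, since the Ricci eigenvalues $-1/2$ and $n/2$ are distinct. We can therefore choose constants such that $g_0$ is a critical point of
\begin{align*}
\mathcal A=(-1)^r\alpha_r+c_1\alpha_1+c_0\alpha_0 .
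\end{align*}

Write $e=e_\nu$. Since $\mathcal A(g_0+e)=\mathcal A(g_0)$, Taylor's formula gives $|\mathcal A''(e,e)|\leq C\|e\|_{C^{2r}}^3$. With $r'=2r+n+1$, Sobolev embedding and interpolation give
\begin{align}\label{cubic}
|\mathcal A''(e,e)|\leq C\|e\|_{H^{r'}}^3\leq C\|e\|_{L^2}^2\|e\|_{H^{3r'}}=o\left(\|e\|_{L^2}^2\right).
\end{align}

By \eqref{gilkey}, $\mathcal A''(e,e)$ is a positive combination of $\|\nabla^{r-2}\Ric'(e)\|^2_{L^2}$ and $\|\nabla^{r-2}\Scal'(e)\|_{L^2}^2$, plus integrals of quadratic expressions in $e$ with at most $2r-2$ derivatives in total. Here primes denote first variations. After integration by parts, the extra terms are bounded by $C\|e\|_{H^{r-1}}^2$.

For divergence free $e$ we have $2\Ric'(e)=\nabla^*\nabla e-\nabla^2\tr e$, up to terms of order zero. The right side has symbol $e\mapsto|\xi|^2e+(\tr e)\,\xi\otimes\xi$, which is injective, as one sees by taking the trace. The elliptic estimate now yields
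\begin{align*}
\|e\|_{H^r}^2\leq C\mathcal A''(e,e)+C\|e\|^2_{H^{r-1}} .
\end{align*}
Use \eqref{cubic} for the first term, and interpolate the second between $H^r$ and $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails, there are metrics $g_\nu\to g_0$ in $C^\infty$, isospectral but not isometric to $g_0$. After pulling back by diffeomorphisms as in Section \ref{heat}, we may assume that $e_\nu=g_\nu-g_0$ is divergence free. It is not zero. Put $\delta_\nu=\|e_\nu\|_{L^2}$ and $f_\nu=e_\nu/\delta_\nu$.

By Proposition \ref{compact} and Rellich's theorem, a subsequence of $f_\nu$ converges in $C^\infty$. The limit $f$ is a divergence free isospectral direction with $\|f\|_{L^2}=1$. By Proposition \ref{infinitesimal} it is also potential. But divergence free tensors are orthogonal to potential ones, so $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deform}]
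Consider the set of $t$ for which $g_t$ is isometric to $g_0$. It is open, by Theorem \ref{main} applied to $g_t$. It is closed, because a subsequence of the isometries converges to an isometry, by the theorems of Arzel\`a--Ascoli and Myers--Steenrod.
\end{proof}

\section{Appendix}

\subsection{Semiclassical traces}

We use the semiclassical calculus of \cite{Zworski} on $\hM$. A family of pseudodifferential operators is \emph{bounded} if each of its symbol seminorms is bounded. The following two facts are standard. We indicate why the estimates are uniform over bounded families.

\begin{lemma}\label{propagator}
Let $P=P_0+\hbar Q$, where $Q$ lies in a bounded family of formally self-adjoint semiclassical differential operators of order two and has principal symbol $q$. Let $\chi\in C_c^\infty(\R)$. Then
\begin{align*}
e^{-iP/\hbar}\chi(P)=e^{-iP_0/\hbar}B+O(\hbar^\infty)
\end{align*}
in trace norm. Here $B$ lies in a bounded family of pseudodifferential operators microsupported in $H^{-1}(\operatorname{supp}\chi)$, and has principal symbol $\chi(H)\exp\left(-i\int_0^1q\circ\Phi_t\,dt\right)$.
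\end{lemma}

\begin{proof}
By the functional calculus, $\chi(P)$ is an operator of this kind, with principal symbol $\chi(H)$. By Egorov's theorem for $P_0$, the operator $Q(t)=e^{itP_0/\hbar}Qe^{-itP_0/\hbar}$ is pseudodifferential on bounded energy regions, with principal symbol $q\circ\Phi_t$. Solve
\begin{align*}
B'(t)=-iQ(t)B(t),\qquad B(0)=\chi(P),
\end{align*}
modulo $O(\hbar^\infty)$ in the symbol calculus. At each order this is a linear ordinary differential equation in $t$. It preserves supports and involves finitely many seminorms of $Q$, and the leading equation gives the stated symbol. Then $e^{-itP_0/\hbar}B(t)$ solves the Schr\"odinger equation of $P$ up to $O(\hbar^\infty)$ in trace norm. Duhamel's formula and unitarity give the claim with $B=B(1)$.
\end{proof}

\begin{lemma}\label{trace}
Let $\phi\in G$ and $\kappa=\phi^{-1}\Phi_1$. Let $B$ range over a bounded family of pseudodifferential operators microsupported in a compact set $\mathcal K$, and write $\sigma(B)$ for the principal symbol.
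\begin{itemize}
\item[(a)] If $\dim\ker(d\kappa-1)\leq d$ at each fixed point in $\mathcal K$, then $\Tr(\phi^*e^{-iP_0/\hbar}B)=O(\hbar^{-d/2})$.
\item[(b)] Suppose that the fixed points near $\mathcal K$ form a compact connected manifold $\mathcal Z$ of dimension $d$, with $T\mathcal Z=\ker(d\kappa-1)$. Then there are a smooth positive density $\mu_{\mathcal Z}$ and unimodular numbers $\theta_{\mathcal Z}(\hbar)$, independent of $B$, such that
\begin{align*}
\Tr(\phi^*e^{-iP_0/\hbar}B)=\hbar^{-d/2}\,\theta_{\mathcal Z}(\hbar)\left(\int_{\mathcal Z}\sigma(B)\,d\mu_{\mathcal Z}+O(\hbar)\right).
\end{align*}
\end{itemize}
\end{lemma}

Part (b) is the trace formula for a clean fixed point set; see \cite[\S\S4--5]{DG} and, in semiclassical form, \cite{Meinrenken,GS}. Its proof writes the trace, modulo $O(\hbar^\infty)$, as a finite sum of integrals $\hbar^{-N/2}\int_{\R^N}e^{i\Psi/\hbar}b$. The phases $\Psi$ do not depend on $B$, and the amplitudes $b$ are controlled by the seminorms of $B$. This gives the uniformity. The critical points of $\Psi$ correspond to the fixed points of $\kappa$, and the nullity of the Hessian is $\dim\ker(d\kappa-1)$. Stationary phase in $N-d$ nondegenerate variables, with the others as parameters, gives (a).

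\subsection{Heat invariants and the choice of gauge}\label{heat}

The heat invariants are defined by $\Tr e^{-t\Delta_g}\sim(4\pi t)^{-\dim M/2}\sum_{r\geq0}\alpha_r(g)t^r$. Thus $\alpha_0$ is the volume and $\alpha_1=\frac16\int\Scal$. For $r\geq3$ one has \cite{Gilkey,BGO}
\begin{align}\label{gilkey}
(-1)^r\alpha_r(g)=c_r\int_M\left((r^2-r-1)|\nabla^{r-2}\Scal|^2+2|\nabla^{r-2}\Ric|^2+\mathcal R_r\right),\qquad c_r>0 .
\end{align}
Here $\mathcal R_r$ is a universal combination of complete contractions of products $\nabla^{j_1}\mathrm{Rm}\otimes\cdots\otimes\nabla^{j_k}\mathrm{Rm}$ of derivatives of the curvature tensor, with $k\geq3$ and $\sum(j_i+2)=2r$.

We also use the following form of Ebin's slice theorem \cite{Ebin}. If $g_\nu\to g_0$ in $C^\infty$, then for large $\nu$ there are diffeomorphisms $\psi_\nu$ such that $\psi_\nu^*g_\nu-g_0$ is divergence free for $g_0$ and tends to zero in $C^\infty$. To obtain them, solve $\operatorname{div}_{g_0}((\exp W)^*g_\nu)=0$ for a vector field $W$ orthogonal to the Killing fields. The left side is always orthogonal to the Killing fields, and its linearization $W\mapsto\operatorname{div}\mathcal L_Wg_0$ is elliptic and invertible on their complement. The implicit function theorem gives solutions tending to zero in $C^{2,1/2}$, and elliptic regularity gives convergence in $C^\infty$.

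\end{document}
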